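\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathcal Z}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\begin{document}

\title{Open manifolds which are not $\Z$-compactifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chapman and Siebenmann proved that a Hilbert cube manifold is
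$\Z$-compactifiable exactly when it is inward tame and two $K$-theoretic
obstructions vanish. For an open manifold $M^n$, $n\ge5$, satisfying these
conditions, Gu and Guilbault compactified $M\times I$, and Gu removed the
interval under extra hypotheses. We show that in general it cannot be
removed: for every $n\ge4$ there is a closed aspherical $n$-manifold whose
universal cover satisfies the Chapman--Siebenmann conditions and has no
$\Z$-compactification. The range of dimensions is sharp. We also show that,
among contractible open $n$-manifolds, neither of $\Z$-compactifiability and
pseudo-collarability implies the other. Finally, we construct closed
aspherical manifolds whose universal covers are not inward tame, and we
answer Bestvina's questions on $\Z$-structures and weak $\Z$-structures in
the negative.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of the following kind of boundary. A
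closed subset $Z$ of a space $\ol X$ is a \emph{$\Z$-set} if there is a
homotopy $H_t:\ol X\to\ol X$ with $H_0=\id$ and
$H_t(\ol X)\cap Z=\varnothing$ for all $t>0$. A metrizable compactification
$\ol X=X\sqcup Z$ in which $Z$ is a $\Z$-set is a
\emph{$\Z$-compactification} of $X$. Manifold boundaries and visual
boundaries of proper CAT(0) spaces are the basic examples. After
multiplication by the Hilbert cube $\Q$, the existence problem was solved
fifty years ago.

\begin{theorem}[Chapman--Siebenmann \cite{CS76}]\label{thm:CS}
For a locally finite polyhedron $X$, the product $X\times\Q$ is
$\Z$-compactifiable if and only if
\begin{enumerate}[(1)]
\item $X$ is inward tame;
\item the finiteness obstruction $\sigma_\infty(X)$ vanishes; and
\item the torsion obstruction $\tau_\infty(X)$ vanishes.
\end{enumerate}
\end{theorem}

Conditions (1)--(3) are therefore necessary for $X$ itself to be
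$\Z$-compactifiable, and Chapman and Siebenmann asked whether they are
sufficient. Guilbault found a $2$-dimensional polyhedral counterexample
\cite{Gui01}. The case of manifolds has remained open; see
\cite{GT03,GG20} and \cite[Question~1.2]{Gu26}.

\begin{question}\label{q:main}
Is every open manifold satisfying Conditions (1)--(3) $\Z$-compactifiable?
\end{question}

Earlier work reduced the stabilization that is needed. Ferry showed that
$\Q$ can be replaced by $I^{2n+5}$ for an $n$-dimensional polyhedron
\cite{Fe00}. For an $n$-manifold $M$ satisfying (1)--(3), $n\ge5$, Gu and
Guilbault showed that $M\times I$ is \emph{completable}, that is, it is
obtained from a compact manifold by deleting a closed subset of the boundary
\cite[Theorem~1.2]{GG20}. Gu then proved that $M$ is $\Z$-compactifiable if
such a completion splits compatibly with the product structure, or if it
retracts suitably to the closure of the middle slice
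\cite[Theorems~1.4 and~1.5]{Gu26}. Our main result answers
Question~\ref{q:main} in the negative, even for universal covers of closed
aspherical manifolds.

\begin{theorem}\label{thm:main}
For every $n\ge4$ there is a closed aspherical PL $n$-manifold whose
universal cover $M$ satisfies Conditions (1)--(3) but admits no
$\Z$-compactification.
\end{theorem}

Thus, for $n\ge5$, the manifold $M\times I$ is completable, but none of its
completions satisfies the hypotheses of \cite{Gu26}. In dimensions at most
three, inward tame manifolds are completable
\cite{Tuc74}, \cite[Section~2]{GG20}. So Question~\ref{q:main} has a
positive answer exactly when $n\le3$.

The same methods settle the relation with pseudo-collars.

\begin{definition}[\cite{Gui00}]
A closed codimension-zero submanifold $N$ which is a neighborhood of
infinity in an open manifold is a \emph{homotopy collar} if
$\partial N\hookrightarrow N$ is a homotopy equivalence. The manifold is
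\emph{pseudo-collarable} if it has arbitrarily small homotopy collars.
\end{definition}

\begin{theorem}\label{thm:collars}
Let $n\ge4$.
\begin{enumerate}[(a)]
\item There is a contractible open PL $n$-manifold which is
pseudo-collarable and satisfies Conditions (1)--(3), but is not
$\Z$-compactifiable.
\item There is a closed aspherical PL $n$-manifold whose universal cover is
$\Z$-compactifiable but not pseudo-collarable.
\end{enumerate}
\end{theorem}

Part (a) answers a question from \cite{Gu20}. Manifolds that are
$\Z$-compactifiable and not pseudo-collarable were first found by Gu: with
noncompact boundary in \cite{Gu21}, and without boundary for $n\ge6$ in
\cite[Theorem~1.3]{Gu26}, where topological $4$-dimensional examples are
also announced. Those open examples are not contractible. Part (b) covers
every possible dimension. It also answers in the negative Guilbault's
question whether universal covers of closed aspherical manifolds are always
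pseudo-collarable \cite{Gui16}, \cite[Question~1.1]{Gu26}.

Our last theorem disproves the aspherical manifold stability conjecture
\cite[Conjecture~5.2]{Gu26}.

\begin{theorem}\label{thm:wild}
For every $n\ge4$ there is a closed aspherical PL $n$-manifold whose
universal cover is not inward tame.
\end{theorem}

Bestvina asked whether every group with a finite classifying space has a
$\Z$-structure, or at least a weak one \cite{Bes96}; see \cite{Gui14} for
positive results. Both answers are negative, as is the answer to
\cite[Question~5.1]{Gu26}.

\begin{corollary}\label{cor:groups}
The fundamental groups of the closed manifolds in Theorem~\ref{thm:main}
have weak $\Z$-structures but no $\Z$-structures. Those in
Theorem~\ref{thm:wild} have no weak $\Z$-structures.
\end{corollary}

The obstruction behind Theorem~\ref{thm:main} is quantitative. Roughly
speaking, duality forces a loop near infinity which dies in a homotopy
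collar $N$ to be a product of commutators of such loops. A
$\Z$-compactification makes this uniform: in the universal cover of $N$, the
commutators can be found within a fixed distance. We defeat this with cycles
of $m$ relations $y_{i+1}^{-1}y_iy_{i+1}=y_i^2$ which travel a distance much
greater than $m$. Such relations go back to Higman \cite{Hi51} and Adams
\cite{Ad55}, and Guilbault and Tinsley used them to build ends of manifolds
\cite{GT03}. To produce the cycles inside a universal cover, we construct a
finite aspherical $2$-complex whose universal cover has loops of length
$O(k)$ winding $2^k-1$ times around one $2$-cell.

Section~\ref{sec:prelim} collects background and three lemmas on the
reflection group trick. Section~\ref{sec:obstruction} establishes the
obstruction. Theorem~\ref{thm:collars} is proved in
Section~\ref{sec:collars}, Theorem~\ref{thm:main} in Section~\ref{sec:main},
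and the remaining statements in Section~\ref{sec:wild}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tameness and \texorpdfstring{$\Z$}{Z}-sets}

Manifolds are PL, ANRs are locally compact and separable metrizable, and
$n\ge4$. A \emph{neighborhood of infinity} is a set whose complement has
compact closure. The value of a homomorphism on an unbased loop is
understood up to conjugacy.

A polyhedron is \emph{inward tame} if it has a cofinal sequence of finitely
dominated closed polyhedral neighborhoods of infinity $N_i$. In that case
every closed polyhedral neighborhood of infinity is finitely dominated. The
obstruction $\sigma_\infty$ vanishes if and only if the $N_i$ have finite
homotopy type. The obstruction $\tau_\infty$ lies in
$\varprojlim^1\Wh(\pi_1N_i)$. When the $N_i$ are homotopy collars, it is
represented by the torsions of the inclusions
$\partial N_i\hookrightarrow\ol{N_i-N_{i+1}}$. See \cite{CS76,GG20}.

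A \emph{weak $\Z$-structure} on a torsion-free group $G$ is a
$\Z$-compactification of an AR on which $G$ acts freely, properly and
cocompactly. It is a \emph{$\Z$-structure} if the diameters of the
translates of each compact set tend to zero in the compactification. We use
the following standard results.

\begin{enumerate}[(F1)]
\item For closed subsets of an ANR $\ol X$, being a $\Z$-set is a local
property. It implies that $U-Z\hookrightarrow U$ is a homotopy equivalence
for every open $U$. If $\ol X$ is compact, it is equivalent to the existence
of maps $\ol X\to\ol X-Z$ arbitrarily close to the identity \cite{He75}.
\item A compact metric space is an ANR if, for every $\epsilon>0$, its
identity is $\epsilon$-homotopic to a map that factors through an ANR
\cite{Ha51}. In particular, a $\Z$-compactification of an ANR is an ANR.
\item If $r:A\to A'$ is a cell-like map of compact ANRs, there are maps
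$g:A'\to A$ and homotopies $\id_A\simeq gr$ whose tracks have arbitrarily
small images under $r$ \cite{Hav75}.
\item If $G$ has a $\Z$-structure, then the universal cover of every finite
$K(G,1)$ is $\Z$-compactifiable (boundary swapping \cite{Bes96,GM19}).
\end{enumerate}

\subsection{A contractible manifold}

The homology sphere $\Sigma^3$ obtained by $1/k$-surgery on a slice knot
bounds a compact contractible $4$-manifold \cite{Go75}. For a hyperbolic
slice knot, such as $6_1$, and large $k$, it is hyperbolic \cite{Th79}. Fix
such a $\Sigma^3=\mathbb H^3/\Pi$. For $n\ge5$, the boundary of
$(\Sigma^3-\Int D^3)\times D^{n-3}$ is a homology sphere with fundamental
group $\Pi$, and it bounds a contractible PL manifold \cite{Ke69}. So for
each $n\ge4$ we may fix a compact contractible $n$-manifold $C$ with
\[
\pi_1(\partial C)=\Pi .
\]
We also fix $\zeta\in\Pi-\{1\}$ and $o\in\mathbb H^3$. The translation
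length of $x\in\Pi$ is denoted by $\ell(x)$. Thus $\ell(\zeta)>0$ and
$d(o,x^jo)\ge\ell(x^j)=|j|\ell(x)$.

\subsection{The reflection group trick}

Call a compact aspherical $n$-manifold $V$ \emph{admissible} if $\partial V$
is nonempty and connected and $\pi_1\partial V\to G=\pi_1V$ is onto. Then
the universal cover $\wt V$ has connected boundary. Lift a flag PL
triangulation of $\partial V$ to $\partial\wt V$, and let $\mathcal W$ be
the associated right-angled Coxeter group. The mirror of a generator is the
dual cell of the corresponding vertex. Gluing copies $w\wt V$,
$w\in\mathcal W$, along mirrors produces a contractible open manifold
$M(V)$. It is the universal cover of a closed aspherical PL manifold, whose
group has finite index in $\mathcal W\rtimes G$; see \cite{Dav83} and
\cite[Section~11.1]{Dav08}.

List the elements of $\mathcal W$ in a sequence so that $ws$ precedes $w$
whenever $s$ is a generator and $ws$ is shorter than $w$. This is possible
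because each element has finitely many reduced expressions. For $w\ne1$,
these generators $s$ span a simplex, and $w\wt V$ meets the earlier chambers
in the union of their mirrors, which is a ball. Thus $M=M(V)$ is a locally
finite union of chambers $V_1=\wt V,V_2,\dots$, and
$M_k=V_1\cup\dots\cup V_k$ is the boundary connected sum of $M_{k-1}$ and
$V_k$ along a PL $(n-1)$-ball $D_k$. The interiors of the $M_k$ exhaust $M$.
Put $O=M-\Int\wt V$.

\begin{lemma}\label{lem:push}
The space $O$ strongly deformation retracts to $\partial\wt V$. Every loop
in $\partial M_k$ is freely homotopic in $M-\Int M_k$ to loops outside any
given compact set.
\end{lemma}

\begin{proof}
The first statement holds because each $D_k\hookrightarrow V_k$ is a
homotopy equivalence. Since $n-1\ge3$, a loop in $\partial M_k$ can be moved
off $D_{k+1}$ within $\partial M_k$. It then lies in $\partial M_{k+1}$, and
we repeat.
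\end{proof}

Call a connected polyhedral neighborhood of infinity in $M$ \emph{outer} if
it contains $O$. Call a homomorphism $\rho:\pi_1\partial\wt V\to\Lambda$
\emph{finitely supported} if, for each loop $\gamma$, it kills $g\gamma$ for
all but finitely many $g\in G$.

\begin{lemma}\label{lem:extend}
A finitely supported homomorphism extends to $\pi_1U$ for some outer $U$. If
$U_1,U_2$ are outer, two homomorphisms $\pi_1U_i\to\Lambda$ that agree on
$\pi_1\partial\wt V$ agree on $\pi_1U$ for some outer
$U\subseteq U_1\cap U_2$.
\end{lemma}

\begin{proof}
Triangulate $V$ and put $T=\partial\wt V\cup\wt V^{(1)}$. As
$(V,\partial V)$ is $1$-connected, there is an equivariant homotopy in
$\wt V$, fixed on $\partial\wt V$, from the inclusion of $T$ to a retraction
$r:T\to\partial\wt V$. Given finitely many simplices of $\wt V$ not in
$\partial\wt V$, delete their open stars from $M$ and keep the component
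containing $O$. Since $M$ is one-ended, this is an outer neighborhood $U$.
By Lemma~\ref{lem:push}, $\pi_1U$ is the quotient of $\pi_1(U\cap T)$ by the
boundaries of the triangles of $U\cap\wt V$.

If $\rho$ is finitely supported, then $\rho r_*$ kills the boundaries of all
but finitely many triangles, including all those in $\partial\wt V$. Delete
the exceptions; then $\rho r_*$ descends to $\pi_1U$. For the second
statement, delete the finitely many simplices not contained in
$U_1\cap U_2$, and the finitely many simplices of $T$ whose tracks leave
$U_1\cap U_2$. Each loop in $U$ based in $\partial\wt V$ is then homotopic
in $U_1\cap U_2$, relative to its base point, into $\partial\wt V$.
\end{proof}

The next lemma adapts an inverse-limit construction that is familiar for
compact chambers \cite{Fi03}; compare also \cite[Proposition~4.1]{Gu26}.

\begin{lemma}\label{lem:limit}
Let $F$ be a point or $\Q$. If $\wt V\times F$ is $\Z$-compactifiable, then
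so is $M(V)\times F$.
\end{lemma}

\begin{proof}
Let $\ol V_k$ be a $\Z$-compactification of $V_k\times F$; it is a compact
AR. Put $\ol M_1=\ol V_1$ and
$\ol M_k=\ol M_{k-1}\cup_{D_k\times F}\ol V_k$. This is a compact AR and, by
(F1), a $\Z$-compactification of $M_k\times F$.

The ball $D_k$ is locally collared in $V_k$, so it has a collar
$D_k\times[0,1]$ with $D_k\times[0,1)$ open in $V_k$
\cite[Chapter~2]{RS72}. Regard $D=D_k\times F$ as a compact convex set and
choose $c\in D$. Retract $\ol V_k$ to $D$ by sending
$(a,t)\in D\times[0,1]$ to $(1-t)a+tc$, and everything else to $c$. The
fiber over $c$ is the AR $\ol V_k-(D\times[0,1))$ with an arc attached at
one end. The other fibers are arcs or points. We obtain a cell-like
retraction $r_k:\ol M_k\to\ol M_{k-1}$. If $H_t:\id\simeq gr_k$ is as in
(F3), then $H_tr_k$ joins $r_k$ to $gr_k$. Hence $\id\simeq r_k$ by a
homotopy whose tracks have arbitrarily small images under $r_k$.

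Let $\ol M=\varprojlim(\ol M_k,r_k)$, with metric $\sum2^{-k}d_k$, where
$d_k\le1$. It contains each $\ol M_k$, and the projection
$p_k:\ol M\to\ol M_k$ moves points by at most $2^{-k}$. By the preceding
paragraph, $p_k\simeq p_{k-1}$ with tracks of diameter at most
$5\cdot2^{-k}$. Concatenating these homotopies for all $k>j$ gives a
homotopy $\id\simeq p_j$ with tracks of diameter at most $5\cdot2^{-j}$. By
(F2), $\ol M$ is an ANR.

Each point of $M\times F$ has an open neighborhood $U$ that misses
$V_j\times F$ for all $j$ greater than some $k$, and then $p_k^{-1}(U)=U$.
So $M\times F$, with its own topology, is open in $\ol M$. Following $p_k$
by a small map $\ol M_k\to M_k\times F$ shows that $M\times F$ is dense and,
by (F1), that its complement is a $\Z$-set.
\end{proof}

\section{An obstruction to \texorpdfstring{$\Z$}{Z}-compactification}
\label{sec:obstruction}

\subsection{Groups with a height function}

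We first construct the groups against which an end will be tested.

\begin{lemma}\label{lem:height}
Let $m\ge1$ and $x\in\Pi-\{1\}$. There are a group
$\Lambda(m,x)=K\rtimes\Pi$, nontrivial elements $\eta_i\in K$ for
$i\in\mathbb Z$, and a \emph{height} $h:K\to\mathbb Z\cup\{-\infty\}$ such
that
\begin{enumerate}[(i)]
\item $\eta_{i+1}^{-1}\eta_i\eta_{i+1}=\eta_i^2$ and
$x\eta_ix^{-1}=\eta_{i+m}$;
\item each $K_b=\{h\le b\}$ is a normal subgroup of $K$, and $K_b/K_{b-1}$
is abelian;
\item each $\kappa\ne1$ has a $\Pi$-conjugate of finite height; and
\item for each $\kappa\in K$ there is a constant $c_\kappa$ with
\[
h(g\kappa g^{-1})\le c_\kappa+\frac{m}{\ell(x)}\,d(o,go)
\qquad(g\in\Pi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of finitely supported real sequences
$\xi=(\xi_i)_{i\in\mathbb Z}$. Put $\varphi_i(\xi)=1$ if $\xi_j=0$ for all
$j>i$, and define the remaining values by the downward recursion
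\[
\varphi_i(\xi)=2^{\xi_{i+1}/\varphi_{i+1}(\xi)} .
\]
Then $\varphi_i$ is positive and depends only on the coordinates above $i$.
Let $\eta_i$ be the permutation of $\Omega$ that adds $\varphi_i(\xi)$ to
$\xi_i$ and fixes the other coordinates. Since
$\varphi_i\circ\eta_{i+1}=2\varphi_i$, we have
$\eta_{i+1}^{-1}\eta_i\eta_{i+1}=\eta_i^2$. Let $P$ be the group generated
by the $\eta_i$. The shift of $\Omega$ induces an automorphism $\theta$ of
$P$ with $\theta(\eta_i)=\eta_{i+1}$.

Each $p\in P$ has the form $(p\xi)_i=\xi_i+p_i(\xi)$, where $p_i$ depends
only on the coordinates above $i$, and $p_i=0$ for almost all $i$. Let
$h(p)$ be the largest $i$ with $p_i\ne0$, and let $h(1)=-\infty$. Then
$h(\theta p)=h(p)+1$. The set $P_b=\{h\le b\}$ is the kernel of the action
on the coordinates above $b$. On it, $p\mapsto p_b$ is a homomorphism to an
abelian group, with kernel $P_{b-1}$.

Let $K$ be the group of functions $\kappa:\Pi\to P$ which satisfy
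$\kappa(ax)=\theta^{-m}\kappa(a)$ and are trivial off finitely many cosets
$a\langle x\rangle$. Let $\Pi$ act by
$(g\kappa g^{-1})(a)=\kappa(g^{-1}a)$, and put $h(\kappa)=h(\kappa(1))$.
Identify $\eta_i$ with the function supported on $\langle x\rangle$ whose
value at $1$ is $\eta_i$. Statements (i)--(iii) follow at once. For (iv),
let $a_1,\dots,a_q$ represent the cosets that support $\kappa$. If
$\kappa(g^{-1})\ne1$, then $g^{-1}=a_ix^j$ for some $i$ and $j$. In that
case
\[
h(g\kappa g^{-1})=h(\kappa(a_i))-mj,
\qquad |j|\ell(x)\le d(o,a_io)+d(o,go).\qedhere
\]
\end{proof}

\begin{definition}\label{def:occurs}
Let $N$ be a connected homotopy collar in an open manifold, with
$\pi_1N=\Pi$. The pair $(m,x)$ \emph{occurs} in $N$ if there are a connected
polyhedral neighborhood of infinity $U\subseteq N$ and a homomorphism
$\rho:\pi_1U\to\Lambda(m,x)$ such that
\begin{enumerate}[(a)]
\item the composite of $\rho$ with the projection to $\Pi$ is induced by
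inclusion; and
\item outside every compact set there is a loop in $U$ which $\rho$ sends
into $K-\{1\}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:obstruction}
Let $N$ be a connected homotopy collar with $\pi_1N=\Pi$ in a
$\Z$-compactifiable open $n$-manifold $M$. Then $\ell(x)/m$ is bounded over
all pairs $(m,x)$ that occur in $N$.
\end{theorem}

\subsection{Duality at infinity}

Let $M\sqcup Z$ be a $\Z$-compactification. By (F1) and (F2),
$\ol N=N\cup Z$ is a compact ANR which strongly deformation retracts to
$\partial N$. Let $E$ be its universal cover and $\wt Z\subset E$ the
preimage of $Z$. Let $E^+$ be obtained from $E$ by attaching an open
exterior collar along the preimage of $\partial N$. Then $\wt Z$ is a
$\Z$-set in $E^+$, and $E^+-\wt Z$ is a simply connected, hence orientable,
$n$-manifold without boundary.

Since $\mathbb H^3/\Pi$ is aspherical, there is an equivariant map
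$f:E\to\mathbb H^3$. Define compact sets
\[
E_r=\{e\in E:d(o,f(e))\le r\},\qquad Z_r=E_r\cap\wt Z .
\]
The next lemma uses the duality argument by which such boundaries are shown
to be homology manifolds; compare \cite{BM91,Bes96}.

\begin{lemma}\label{lem:duality}
Let $A'\subseteq A$ be compact subsets of $E^+$. Suppose there is a homotopy
$H_t$ of $E^+$ with $H_0=\id$ such that $H_1(E^+)$ and all the sets
$H_t(E^+-A)$ miss $A'$. Then, with any constant coefficients, the
restriction to $A'\cap\wt Z$ of each class in $\check H^k(A\cap\wt Z)$
extends over $A'$.
\end{lemma}

\begin{proof}
Alexander duality in $E^+-\wt Z$ \cite[Section~6.9]{Sp66} and (F1) give
isomorphisms
\[
\check H^{k+1}(A,A\cap\wt Z)\cong\check H^{k+1}_c(A-\wt Z)
\cong H_{n-k-1}(E^+,E^+-A),
\]
natural in $A$. The homotopy shows that $(E^+,E^+-A)\to(E^+,E^+-A')$ is zero
on homology. Hence the restricted class has zero coboundary in
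$\check H^{k+1}(A',A'\cap\wt Z)$.
\end{proof}

\begin{lemma}\label{lem:uniform}
The space $\wt Z$ is locally path connected. Moreover, there is a constant
$c$ such that, for every $r$ and every abelian group $\mathcal A$, each
principal $\mathcal A$-covering of $Z_{r+c}$ has trivial holonomy along all
loops in $Z_r$.
\end{lemma}

\begin{proof}
Let $A$ be a compact neighborhood in $E^+$ of a point $z\in\wt Z$. Cutting
off a $\Z$-set homotopy gives a homotopy $H_t$, stationary outside $A$, with
$z\notin H_1(A)$. Choose a compact connected neighborhood $A'\subseteq A$ of
$z$ which misses $H_1(A)$. By Lemma~\ref{lem:duality} with $k=0$, every
locally constant function on $A\cap\wt Z$ is constant on $A'\cap\wt Z$. So
$A'\cap\wt Z$ lies in one component of the compactum $A\cap\wt Z$. Thus
$\wt Z$ is locally connected. Being locally compact and metrizable, it is
locally path connected.

Lift the deformation of $\ol N$ onto $\partial N$. By compactness, the
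$f$-images of its tracks have diameter less than some $c_1$. Extend it by
the identity to $E^+$, and follow it by a push into the open exterior
collar. The result satisfies the hypothesis of Lemma~\ref{lem:duality} for
$A=E_{r+c_1}$ and $A'=E_r$. Principal $\mathcal A$-coverings are classified
by $\check H^1(\,\cdot\,;\mathcal A)$. So the restriction to $Z_r$ of such a
covering of $Z_{r+c_1}$ extends over $E_r$, for every $r$.

It now suffices to find $c_2$ such that every loop $\gamma$ in $E_r$
contracts in $E_{r+c_2}$; then $c=c_1+c_2$ works. The action on the simply
connected ANR $E$ is proper and cocompact. Hence $f(E)$ is coarsely dense
and, measuring sizes through $f$, points at bounded distance are joined by
uniformly bounded paths, and bounded loops bound uniformly bounded disks.
Cone $f\gamma$ to $o$, and triangulate the resulting singular disk with mesh
less than $1$. Extend $\gamma$ over its vertices, edges and triangles in
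turn. The $f$-image of the extension stays within a uniform distance of the
cone, and the cone lies in the ball of radius $r$ about $o$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Let $(m,x)$ occur, with data $U$ and $\rho$, and put
$\Lambda=\Lambda(m,x)$. By (F1), the principal $\Lambda$-covering of
$\Int U$ defined by $\rho$ extends over $\Int U\cup Z$. Let
$\widehat Z\to Z$ be its restriction. By Definition~\ref{def:occurs}(a), we
may identify $\widehat Z/K$ equivariantly with $\wt Z$. A loop in $\wt Z$
therefore has a holonomy in $K$, defined up to conjugacy in $K$, and so it
has a well-defined height. Let $b(r)$ be the supremum of the heights of the
loops in $Z_r$.

\emph{Step 1: $b(r_0)>-\infty$ for some $r_0$.}
The compactum $Z$ is locally path connected and $\Int U\cup Z$ is an ANR. So
loops sufficiently close to $Z$ are freely homotopic in $\Int U\cup Z$ to
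loops in $Z$. By Definition~\ref{def:occurs}(b), some loop in $Z$ has
holonomy $\kappa\in K-\{1\}$. Its lifts to $\wt Z$ are loops, and their
holonomies include all $\Pi$-conjugates of $\kappa$. Apply
Lemma~\ref{lem:height}(iii).

\emph{Step 2: $b(r)\le c'+mr/\ell(x)$, with $c'$ independent of $r$.}
Choose a relatively compact open set $D\subset\widehat Z$ with
$\Lambda D=\widehat Z$. Its image in $\mathbb H^3$ lies within some distance
$R$ of $o$. Only finitely many elements $\kappa g\in K\rtimes\Pi$ satisfy
$\kappa gD\cap D\ne\varnothing$; let $\Phi$ be the set of their
$K$-components.

A loop in $Z_r$ lifts to a path from a point $e\in\widehat Z$ to $\kappa e$,
where $\kappa$ is its holonomy. Cover this path by a chain of translates
$\kappa_ig_iD$, $0\le i\le q$, each meeting the path and the next translate,
with $\kappa_qg_q=\kappa\kappa_0g_0$. Then $d(o,g_io)\le r+R$, and
$\kappa_{i+1}=\kappa_i\,g_i\phi_ig_i^{-1}$ with $\phi_i\in\Phi$. Hence
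\[
\kappa_0^{-1}\kappa\kappa_0=\prod_{i=0}^{q-1}g_i\phi_ig_i^{-1}.
\]
The estimate follows from Lemma~\ref{lem:height}(ii) and (iv).

\emph{Step 3: $b(r+c+1)\ge b(r)+1$ for $r\ge r_0$.}
Put $b=b(r+c+1)$, which is an integer by the first two steps. The set
$\{z\in\wt Z:d(o,f(z))<r+c+1\}$ is open, hence locally path connected, and
all its loops have holonomy in $K_b$. Over this set the $K$-covering
$\widehat Z\to\wt Z$ therefore reduces to a $K_b$-covering. Dividing by
$K_{b-1}$ and restricting gives an abelian covering of $Z_{r+c}$. By
Lemma~\ref{lem:uniform}, every loop in $Z_r$ has holonomy in $K_{b-1}$.

Together the three steps give, for all $k\ge0$,
\[
b(r_0)+k\le c'+\frac{m}{\ell(x)}\bigl(r_0+k(c+1)\bigr).
\]
Letting $k\to\infty$ yields $\ell(x)/m\le c+1$. The constant $c$ does not
depend on $(m,x)$.
\end{proof}

\section{\texorpdfstring{$\Z$}{Z}-compactifiability and pseudo-collarability}
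\label{sec:collars}

\subsection{A reverse plus construction}

Reverse plus constructions in high dimensions appear in \cite{GT03,Ro15}.
The version below also works in dimension four, where it amounts to the
familiar exchange of dotted and zero-framed circles.

\begin{lemma}\label{lem:plus}
Let $\Sigma$ be a closed connected $(n-1)$-manifold with fundamental group
$\Gamma$. Let $w_1,\dots,w_k$ lie in the normal closure of $y_1,\dots,y_k$
in the free product $\Gamma*F(y_1,\dots,y_k)$, and put
\[
\Gamma'=\langle\Gamma,y_1,\dots,y_k\mid w_i^{-1}y_iw_i=y_i^2\rangle .
\]
There is a compact cobordism $(W,\Sigma,\Sigma')$, with $\Sigma'$ connected,
such that $\Sigma\hookrightarrow W$ is a simple homotopy equivalence and
$\pi_1\Sigma'\to\pi_1W=\Gamma$ factors as
$\pi_1\Sigma'\twoheadrightarrow\Gamma'\twoheadrightarrow\Gamma$, where the
second map kills the $y_i$.
\end{lemma}

\begin{proof}
In disjoint balls in $\Sigma$ choose standard Hopf links
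$Y_i\sqcup R_i^0$, where $Y_i$ is an $(n-3)$-sphere and $R_i^0$ is a circle.
Write $Y$ and $R^0$ for the unions. Then
$\pi_1(\Sigma-Y)=\Gamma*F(y_1,\dots,y_k)$, and $R_i^0$ represents $y_i$.

The $i$th relator is $c_iy_i$, where $c_i=w_i^{-1}y_i^{-1}w_iy_i$. The
element $c_i$ lies in the commutator subgroup of a subgroup generated by
finitely many conjugates of the $y_j$. Each such conjugate is a meridian of
$Y$, reached along an arc from a fixed point of $R_i^0$. Since $n-1\ge3$, we
can choose these arcs to form disjoint embedded trees, one for each $i$,
which otherwise miss the link. A regular neighborhood of the $i$th tree is a
ball $\mathbb B_i=D^2\times D^{n-4}\times I$ with
\[
R^0\cap\mathbb B_i=\{(b,0)\}\times I,\qquad
Y\cap\mathbb B_i=\{a_1,\dots,a_q\}\times D^{n-4}\times I .
\]
The element $c_i$ is represented by a null-homologous PL loop $\beta$ in
$\Int D^2-\{a_1,\dots,a_q\}$, based at $b$. Replace $R^0\cap\mathbb B_i$ by
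the arc $\{(\beta(t),0,t)\}$. This gives a link $R$ in $\Sigma-Y$ whose
$i$th component represents $c_iy_i$.

If $Y$ is ignored, each new arc can be straightened within $\mathbb B_i$. So
there is a homeomorphism $g$, isotopic to the identity and supported in the
balls, with $g(R)=R^0$. Let $D$ be a component of $Y\cap\mathbb B_i$. The
disks $D$ and $g(D)$ have the same boundary and lie in
$\mathbb B_i-R^0\simeq S^{n-3}$. The only obstruction to a homotopy between
them, relative to the boundary, is a degree. Embed $\mathbb B_i$ in
$S^{n-1}$ and close up the disks and arcs outside it. That degree is then
\[
\lk(gD,R^0)-\lk(D,R^0)=\lk(D,R)-\lk(D,R^0).
\]
Up to sign this is the winding number of $\beta$ about some $a_j$, which is
zero. Hence each $g(Y_j)$ is homotopic to $Y_j$ in $\Sigma-R^0$.

Push the standard disks bounded by $R^0\times\{1\}$ into $\Sigma\times I$
and remove thin neighborhoods of them. The result is $\Sigma\times I$ with
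$k$ trivial $(n-3)$-handles, and $(n-2)$-handles attached along $Y$ would
cancel them. Attach $(n-2)$-handles along $g(Y)$ instead, with the standard
framings transported by $g$, and call the result $W$. The attaching maps are
homotopic to the cancelling ones, so $\Sigma\hookrightarrow W$ is a simple
homotopy equivalence.

Via $g$, the other end $\Sigma'$ is obtained from $\Sigma$ by surgery on
$Y\sqcup R$. Surgery on $Y$ gives $\Sigma\#k(S^1\times S^{n-2})$. The trace
of the further surgery on $R$ has fundamental group $\Gamma'$. It is built
on $\Sigma'$ with handles of index $n-2\ge2$, so $\Sigma'$ is connected and
$\pi_1\Sigma'\to\Gamma'$ is onto. Finally, every loop in $\Sigma'$ can be
moved into $\Sigma-(Y\cup R)$, and there both maps to $\Gamma$ are induced
by the inclusion into $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collars}(a)]
Put $\Sigma_0=\partial C$. Given $\Sigma_{j-1}$ and an epimorphism
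$\pi_1\Sigma_{j-1}\to\Pi$, choose an element $x_j$ mapping to $\zeta^j$.
Apply Lemma~\ref{lem:plus} with one generator $y$ and $w=x_jyx_j^{-1}$. We
get a cobordism $(W_j,\Sigma_{j-1},\Sigma_j)$ and an epimorphism
$\pi_1\Sigma_j\to\pi_1\Sigma_{j-1}\to\Pi$. Let
\[
M=C\cup W_1\cup W_2\cup\cdots,\qquad N_j=W_{j+1}\cup W_{j+2}\cup\cdots .
\]
The $N_j$ are homotopy collars and all the torsions vanish. So $M$ is
contractible and pseudo-collarable, and it satisfies Conditions (1)--(3).

Map $\pi_1\Sigma_{j-1}$ to $\Pi$ and $y$ to $\eta_0\in\Lambda(1,\zeta^j)$.
Then $w$ goes to $\eta_1$, so the relation is respected. We obtain
$\rho:\pi_1N_j=\pi_1\Sigma_j\to\Lambda(1,\zeta^j)$, lifting the map to
$\pi_1N_0=\Pi$. Each $\pi_1\Sigma_k\to\pi_1N_j$, $k\ge j$, is onto, so each
$\Sigma_k$ contains a loop sent to $\eta_0$. Thus $(1,\zeta^j)$ occurs in
$N_0$ for every $j$. By Theorem~\ref{thm:obstruction}, $M$ is not
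$\Z$-compactifiable.
\end{proof}

\subsection{Relations along a Cayley graph}\label{sub:decorate}

Let $B$ be an admissible $n$-manifold with $G=\pi_1B$. Choose finitely many
based loops in $\partial B$ that generate $G$, and let $\mathcal S$ consist
of these loops and their formal inverses. They determine a map of the Cayley
graph of $G$ into $\partial\wt B$. Apply Lemma~\ref{lem:plus} to
$\partial B$, with generators $y_a$ for $a\in\mathcal S$ and
\[
w_a=a\Bigl(\prod_{a'\in\mathcal S}y_{a'}\Bigr)a^{-1},
\]
the product being taken in a fixed order. We call $V=B\cup W$ the
\emph{decoration} of $B$. It is admissible, and $B\hookrightarrow V$ is a
simple homotopy equivalence.

Attach circles and $2$-cells to $\partial B$ according to the presentation
of $\Gamma'$, and let $\mathcal Y$ be the $G$-cover of the resulting
complex. It consists of $\partial\wt B$ together with, for each directed
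edge $e$ of the Cayley graph, a loop $y_e$ at the initial vertex of $e$ and
a $2$-cell imposing
\begin{equation}\label{eq:relation}
w_e^{-1}y_ew_e=y_e^2,\qquad w_e=e\Bigl(\prod_{e'}y_{e'}\Bigr)e^{-1}.
\end{equation}
Here $e'$ runs over the edges leaving the terminal vertex of $e$. Note that
\eqref{eq:relation} holds automatically when $y_e$ is sent to $1$.

The epimorphism $\pi_1\partial V\to\Gamma'$ restricts to an epimorphism
\[
\pi_1\partial\wt V\twoheadrightarrow\pi_1\mathcal Y,
\]
which is $G$-equivariant on free homotopy classes. Every loop in
$\mathcal Y$ is a product of a loop in $\partial\wt B$ and conjugates of
finitely many $y_e^{\pm1}$. Consequently, \emph{a homomorphism on
$\pi_1\mathcal Y$ which is finitely supported on $\pi_1\partial\wt B$ and
kills all but finitely many $y_e$ induces a finitely supported homomorphism
on $\pi_1\partial\wt V$.}

The next proof plays perfect kernels against solvable ones, in the manner of
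\cite{GT03}.

\begin{proof}[Proof of Theorem~\ref{thm:collars}(b)]
Let $V$ be the decoration of $B=T^2\times D^{n-2}$, using the standard
generators of $\mathbb Z^2$, and let $M=M(V)$. By (F4), $\wt V$ is
$\Z$-compactifiable. By Lemma~\ref{lem:limit}, so is $M$.

Let $e_0,\dots,e_3$ be the edge path around the square $[0,1]^2$ starting at
the origin. For $j\ge1$ let $e_{-j}$ run from $(-j,0)$ to $(1-j,0)$. Let
\[
\Lambda_0=\langle z_0,\dots,z_3\mid z_{i+1}^{-1}z_iz_{i+1}=z_i^2,\
0\le i\le3\rangle,\qquad z_4=z_0,
\]
be Higman's group; its generators have infinite order \cite{Hi51}.
Inductively, let $z_{1-j}^{-1}$ act on $\mathbb Q$ by doubling, and let
$A_j$ be the induced $\Lambda_{j-1}$-module. Put
$\Lambda_j=A_j\rtimes\Lambda_{j-1}$ and $z_{-j}=1\in\mathbb Q\subset A_j$.
Then $z_{-j}$ has infinite order, $z_{1-j}^{-1}z_{-j}z_{1-j}=z_{-j}^2$, and
the kernel of $\Lambda_j\to\Lambda_0$ is solvable.

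Send $y_{e_i}$ to $z_i$ for $-j\le i\le3$, and kill $\pi_1\partial\wt B$ and
all other $y_e$. This respects \eqref{eq:relation}. We obtain finitely
supported homomorphisms $\rho_j:\pi_1\partial\wt V\to\Lambda_j$, all lifting
$\rho_0$. Choose a loop $\lambda_1$ in $\partial\wt V$ mapping to
$y_{e_{-1}}$, and let $\lambda_j$ be its translate mapping to $y_{e_{-j}}$.

Suppose $M$ is pseudo-collarable. By Lemma~\ref{lem:extend}, extend $\rho_0$
to an outer neighborhood $U_0$. Choose a homotopy collar $N_1\subseteq U_0$,
and $k$ with $M-\Int M_k\subseteq N_1$. Since $\lambda_1$ contracts in
$\wt V$, there is $j$ such that $\lambda_j$ contracts in $N_1$ and misses
$D_2,\dots,D_k$. In particular $\lambda_j$ lies in $\partial M_k$. By
Lemma~\ref{lem:extend} again, $\rho_j$ extends to an outer $U\subseteq U_0$
on which it still lifts $\rho_0$. Choose a homotopy collar
$N_2\subseteq U\cap\Int N_1$.

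For nested homotopy collars, the kernel $\mathcal P$ of
$\pi_1N_2\to\pi_1N_1$ is perfect \cite{Gui00,Gu20}. Since $\rho_0$ kills
$\mathcal P$, the group $\rho_j(\mathcal P)$ is both perfect and solvable,
hence trivial. On the other hand, Lemma~\ref{lem:push} moves $\lambda_j$
into $N_2$ within $M-\Int M_k\subseteq U\cap N_1$. The resulting loop lies
in $\mathcal P$, and $\rho_j$ sends it to a conjugate of $z_{-j}\ne1$. This
is a contradiction.
\end{proof}

\section{Universal covers with no \texorpdfstring{$\Z$}{Z}-compactification}
\label{sec:main}

\subsection{Thickening a \texorpdfstring{$2$}{2}-complex}

Let $X$ be a finite aspherical presentation complex, and let $\Delta$ be an
oriented open $2$-cell of $\wt X$. A closed edge path $\gamma$ in $\wt X$
bounds a unique cellular $2$-chain. The coefficient of $\Delta$ in that
chain is the \emph{winding number} $\omega(\gamma)$. It identifies
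$H_1(\wt X-\Delta)$ with $\mathbb Z$, and $\omega(\partial\Delta)=1$. The
following thickening records winding numbers in the group $\Pi$.

\begin{lemma}\label{lem:thicken}
There are an admissible $n$-manifold $B$ simple homotopy equivalent to $X$,
loops in $\partial B$ representing the generators, and a copy
$C_0\subset\Int\wt B$ of $C$, with a homotopy equivalence
\[
\wt B-\Int C_0\simeq(\wt X-\Delta)\cup(S^1\times I)\cup\partial C .
\]
Here the annulus joins $\partial\Delta$ to a loop representing $\zeta$. The
equivalence respects, up to homotopy, the maps of $\partial C$ and of the
Cayley graph $\wt X^{(1)}$ into the two sides.
\end{lemma}

\begin{proof}
Thicken $X^{(1)}$ to an orientable $n$-dimensional $1$-handlebody. In its
boundary, represent the relators by disjoint circles with neighborhoods
$S^1\times D^{n-2}$, and represent the generators by loops missing these
neighborhoods. Attach a $2$-handle for each relator except the one
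corresponding to $\Delta$. For that relator attach $C$ instead, along a
neighborhood of a circle in $\partial C$ representing $\zeta$. Since $C$ is
contractible, the sum theorem for torsion shows that the result $B$ is
simple homotopy equivalent to $X$. Its boundary is connected and carries the
generators. The closure of the complement of the lift of $C$ corresponding
to $\Delta$ is homotopy equivalent to $\wt X-\Delta$. Let $C_0$ be that lift
with an open boundary collar removed.
\end{proof}

\subsection{A complex with exponential winding}

A \emph{circuit} is a closed edge path whose edges have distinct initial
vertices. The length of a path $\gamma$ is denoted by $|\gamma|$.

\begin{proposition}\label{prop:winding}
There are a finite aspherical presentation complex $X$ and an open $2$-cell
$\Delta$ of $\wt X$ such that
\begin{enumerate}[(i)]
\item the attaching map $S^1\to\wt X-\Delta$ is a homotopy equivalence;
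\item $\wt X$ satisfies Conditions (1)--(3); and
\item $|\omega(\gamma)|/|\gamma|$ is unbounded over the circuits $\gamma$ in
$\wt X$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The group.} We build it from a free group by successive HNN extensions
along finitely generated free subgroups, with one relator for each element
of a basis. Let $F_3$ be free on $r,p,q$, and define an automorphism $\phi$
by
\[
\phi(r)=r,\qquad\phi(p)=rpr^{-1},\qquad\phi(q)=r^{-1}qr .
\]
The elements $p_i=\phi^i(p)=r^ipr^{-i}$ and $q_i=\phi^i(q)=r^{-i}qr^i$, for
$i\in\mathbb Z$, freely generate a subgroup. Hence so do the successive
quotients
\[
u_i=p_i^{-1}q_i=\phi^i(u),\qquad v_i=q_i^{-1}p_{i+1}=\phi^i(v),
\]
where $u$ and $v$ abbreviate the words $p^{-1}q$ and $q^{-1}rpr^{-1}$. Let
$J_u$, $J_v$ and $J=J_u*J_v$ be generated by the $u_i$, by the $v_i$, and by
both. Put
\[
G_0=\langle F_3,s,t\mid as=s\phi^{-1}(a),\ at=t\phi^{-1}(a)
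\ \text{ for } a=r,p,q\rangle .
\]
In $G_0$ we have $s^ius^{-i}=u_i$ and $t^ivt^{-i}=v_i$. Therefore
$\langle s,u\rangle=J_u\rtimes\langle s\rangle$ is free on $s,u$, and it
meets $F_3$ in $J_u$. Likewise $\langle t,v\rangle$ is free on $t,v$ and
meets $F_3$ in $J_v$. So we may form the double HNN extension
\begin{align*}
G_1=\langle G_0,S,T\mid{}& SsS^{-1}=s,\ SuS^{-1}=sus^{-1},\\
&TtT^{-1}=t,\ TvT^{-1}=tvt^{-1}\rangle .
\end{align*}

We claim that $S,T,u,v$ freely generate a subgroup of $G_1$. The abstract
free group on these four letters is the double HNN extension of $J$ with
relations $Su_iS^{-1}=u_{i+1}$ and $Tv_iT^{-1}=v_{i+1}$. Since
$J\cap\langle s,u\rangle=J_u$ and $J\cap\langle t,v\rangle=J_v$, a reduced
word for that extension is also reduced for $G_1$. Britton's lemma proves
the claim. We may now form
\begin{align*}
G_2=\langle G_1,z\mid{}& zSz^{-1}=S,\ zuz^{-1}=SuS^{-1},\\
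&zTz^{-1}=T,\ zvz^{-1}=TvT^{-1}\rangle .
\end{align*}
The elements $g_1=uvz$, $g_2=z$ and $g_3=s$ have infinite order. Finally put
\[
G=\langle G_2,d_1,d_2,d_3\mid d_jg_jd_j^{-1}=g_j^2,\ j=1,2,3\rangle .
\]
Let $X$ be the complex of this presentation. Let $\Delta$ be the square with
vertices $1,r,rt,t$ that comes from the relation $rt=tr$.

\emph{Asphericity, (i) and (ii).} We show that, for every finite set
$\mathcal D$ of open $2$-cells, $\wt X-\bigcup\mathcal D$ is homotopy
equivalent to a graph. Use induction along the HNN extensions, starting with
a tree. At each stage the universal cover is formed from copies of the
previous one by attaching strips $\mathcal T\times I$ along
$\mathcal T\times\partial I$, where $\mathcal T$ is a tree. A strip with
some open squares removed collapses to a graph. Gluing along the
contractible space $\mathcal T$ has the same effect on homotopy type as
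joining by an arc. This completes the induction.

Taking $\mathcal D=\varnothing$ shows that $\wt X$ is contractible. Hence
$H_1(\wt X-\bigcup\mathcal D)$ is free on the boundaries of the removed
cells, and $\wt X-\bigcup\mathcal D$ is homotopy equivalent to a wedge of
$|\mathcal D|$ circles. This gives (i). If $N$ is a cofinite subcomplex,
then $N\cup\wt X^{(1)}$ has the form $\wt X-\bigcup\mathcal D$ and is
obtained from $N$ by adding finitely many vertices and edges. So $N$ has
finitely many components, and each is a retract of that space. Each is
therefore homotopy equivalent to a finite graph. Since Whitehead groups of
free groups vanish \cite{St65}, (ii) follows.

\emph{Proof of (iii).} For $k\ge1$ put $\nu=2^k$ and
$\hat g_j=d_j^kg_jd_j^{-k}$. Consider the edge path from $1$ spelled by
\[
\gamma_k=p\,\hat g_1\,\hat g_2^{-1}\,\hat g_3\,p^{-1}\,\hat g_3^{-1}.
\]
Its length is $8k+O(1)$. The $d_j$-relations turn $\hat g_j$ into $g_j^\nu$.
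The word $(uvz)^\nu z^{-\nu}$ is freely equal to
$\prod_{i=0}^{\nu-1}(z^iuz^{-i})(z^ivz^{-i})$. The $z$-relations turn the
two factors into $S^iuS^{-i}$ and $T^ivT^{-i}$, and the $S$- and
$T$-relations turn these into $s^ius^{-i}$ and $t^ivt^{-i}$. So, without
using any relation of $G_0$, we have changed $\gamma_k$ into
\[
\gamma_k'=p\,\Bigl(\prod_{i=0}^{\nu-1}(s^ius^{-i})(t^ivt^{-i})\Bigr)
s^\nu p^{-1}s^{-\nu}.
\]
This path visits $p_0,q_0,p_1,q_1,\dots,p_\nu$ in turn and then returns to
$1$. Thus $\gamma_k$ is closed, and $\omega(\gamma_k)=\omega(\gamma_k')$.

The path $\gamma_k'$ lies in the Cayley complex of $G_0$, a contractible
subcomplex of $\wt X$. On that subcomplex define a $1$-cochain $\alpha$ as
follows. It equals $1$ on the edge from $g$ to $gt$ if $g\in F_3$ and the
reduced word for $g$ begins with a positive power of $r$. It equals $0$ on
all other edges. A cell for the relation $at=t\phi^{-1}(a)$ has two
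$t$-edges, which start at $g$ and $ga$ and are traversed in opposite
directions. Their $\alpha$-values differ only when $g=1$ and $a=r$. Hence
$\delta\alpha$ is, up to sign, the indicator function of $\Delta$, and
$\omega(\gamma_k')=\pm\alpha(\gamma_k')$.

For $i\ge1$, the subpath $t^ivt^{-i}$ contains exactly two $t$-edges that
start in $F_3$. The first starts at $q_i=r^{-i}qr^i$ and contributes $0$.
The last starts at $p_{i+1}=r^{i+1}pr^{-i-1}$, is traversed backwards, and
contributes $-1$. Therefore
\[
|\omega(\gamma_k)|=2^k-1 .
\]
Cut $\gamma_k$ at repeated vertices into circuits. Lengths and winding
numbers both add, so one of the circuits has ratio at least
$(2^k-1)/|\gamma_k|$.
\end{proof}

\subsection{The counterexamples}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $X$ and $\Delta$ from Proposition~\ref{prop:winding}, and take $B$,
$C_0$ and the generating loops from Lemma~\ref{lem:thicken}. Let $V$ be the
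decoration of $B$. Then $M=M(V)$ is the universal cover of a closed
aspherical PL $n$-manifold.

Since $V$ and $X$ are simple homotopy equivalent, $V\times\Q$ and
$X\times\Q$ are homeomorphic \cite{We71}, and so are their universal covers.
By Proposition~\ref{prop:winding}(ii) and Theorem~\ref{thm:CS},
$\wt V\times\Q$ is $\Z$-compactifiable. By Lemma~\ref{lem:limit}, so is
$M\times\Q$. Hence $M$ satisfies Conditions (1)--(3).

Put $N=M-\Int C_0$. By Lemma~\ref{lem:push} it deformation retracts to
$\wt V-\Int C_0$, and hence to $\wt B-\Int C_0$. By Lemma~\ref{lem:thicken}
and Proposition~\ref{prop:winding}(i), $N$ is a homotopy collar with
$\pi_1N=\Pi$. Write $\chi$ for all inclusion-induced homomorphisms to this
group. A closed path $\gamma$ in the Cayley graph is sent by $\chi$ to a
conjugate of $\zeta^{\omega(\gamma)}$. On $\pi_1\partial\wt B$ the
homomorphism $\chi$ is finitely supported, because each loop bounds a
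singular disk in $\wt B$, and almost all translates of that disk miss $C_0$.

Let $\gamma=e_0e_1\cdots e_{m-1}$ be a circuit with $\omega(\gamma)\ne0$.
Use its initial vertex as base point and put $x=\chi(\gamma)$. Join
$y_{e_i}$ to the base point along $e_0\cdots e_{i-1}$. In the notation of
Section~\ref{sub:decorate}, define $\pi_1\mathcal Y\to\Lambda(m,x)$ to be
$\chi$ on $\pi_1\partial\wt B$, and by
\[
y_{e_i}\longmapsto\eta_i\quad(0\le i<m),\qquad
y_e\longmapsto1\quad\text{for all other } e .
\]
Exactly one edge of $\gamma$ leaves each of its vertices. So $w_{e_i}$ is
sent to $\eta_{i+1}$ for $i<m-1$, and $w_{e_{m-1}}$ is sent to
$x\eta_0x^{-1}=\eta_m$. By Lemma~\ref{lem:height}(i), all the relations
\eqref{eq:relation} hold.

We obtain a finitely supported homomorphism
$\rho:\pi_1\partial\wt V\to\Lambda(m,x)$. By Lemma~\ref{lem:plus}, its
projection to $\Pi$ is $\chi$. By Lemma~\ref{lem:extend}, it extends to an
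outer neighborhood $U\subseteq N$ on which its projection is still $\chi$.
Some loop in $\partial\wt V$ is sent to $\eta_0$, and Lemma~\ref{lem:push}
moves this loop within $O\subseteq U$ off any compact set. Thus $(m,x)$
occurs in $N$, and
\[
\frac{\ell(x)}{m}=\ell(\zeta)\,\frac{|\omega(\gamma)|}{|\gamma|}.
\]
By Proposition~\ref{prop:winding}(iii) these ratios are unbounded.
Theorem~\ref{thm:obstruction} shows that $M$ has no $\Z$-compactification.
\end{proof}

\section{Tameness and boundaries of groups}\label{sec:wild}

\subsection{A Bestvina--Brady group}

Theorem~\ref{thm:wild} comes from a different $2$-complex. We use the scaled
copies of the defining complex that Bestvina and Brady found in their level
sets \cite{BB97}.

\begin{proposition}\label{prop:BB}
There are a finite aspherical presentation complex $X$ and an open $2$-cell
$\Delta$ of $\wt X$ such that $\pi_1(\wt X-\Delta)$ is not finitely
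generated.
\end{proposition}

\begin{proof}
The complex of the presentation $\langle y,t\mid tyt^{-1}y^{-2},\,t\rangle$
is contractible. Let $L$ be a flag triangulation of it with a triangle
$\Theta=\{a,b,c\}$ in the interior of the second $2$-cell. Then
$L^-=L-\Int\Theta$ deformation retracts to the complex of
$\langle y,t\mid tyt^{-1}y^{-2}\rangle$, and $\partial\Theta$ represents
$t$. Put $R=\mathbb Q[t^{\pm1}]$. In the infinite cyclic cover of this
one-relator complex, the boundary of a $2$-cell is $t-2$ times a $y$-edge.
Hence
\begin{equation}\label{eq:twisted}
H_2\bigl(L^-;R/(t-2)\bigr)\ne0 .
\end{equation}

Let $A_L$ be the right-angled Artin group of $L$, and let $H_L$ be the
kernel of the map $A_L\to\mathbb Z$ sending each generator to $1$. This map
extends affinely over the universal cover of the Salvetti complex. Let
$\wt X$ be the zero level set. It is a $2$-complex on which $H_L$ acts
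freely, cocompactly, and transitively on vertices. Since $L$ is
contractible, so is $\wt X$ \cite{BB97}. Put $X=\wt X/H_L$, and let $\Delta$
be the open triangle with vertices $1$, $a^{-1}b$, $a^{-1}c$.

For $k\ge1$, each simplex of $L$ spans a positive orthant at the vertex
$a^{-k}$. The union of these orthants is embedded, as one sees by
abelianizing. It meets $\wt X$ in a copy $L_k$ of $L$ in which every
triangle is divided into $k^2$ cells. The copy of $\Theta$ contains $\Delta$
as its corner cell at $1$, with an orientation independent of $k$. So the
copy $L_k^-$ of $L^-$ lies in $\wt X-\Delta$. With $\Delta$ suitably
oriented, $\omega$ restricts on every $L_k^-$ to the exponent sum in $t$.

Let $\mathcal C$ be the rational cellular chain complex of the infinite
cyclic cover of $\wt X-\Delta$ defined by $\omega$. It is a $2$-dimensional
complex of free $R$-modules. Subdividing a nonzero cycle from
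\eqref{eq:twisted} gives a $2$-cycle of $\mathcal C/(t-2)$ on $L_k^-$ whose
support contains at least $k^2$ cells. The supports in a finite-dimensional
space of chains have bounded size. Hence $H_2(\mathcal C/(t-2))$ is
infinite-dimensional.

Next, $H_2(\mathcal C/(t-1))=H_2(\wt X-\Delta;\mathbb Q)=0$. So each
$2$-cycle of $\mathcal C$ is divisible by all powers of $t-1$, and
$H_2(\mathcal C)=0$. The coefficient sequence now identifies
$H_2(\mathcal C/(t-2))$ with the kernel of $t-2$ on $H_1(\mathcal C)$. If
$\pi_1(\wt X-\Delta)$ were finitely generated, then $H_1(\mathcal C)$ would
be a finitely generated module over the Noetherian ring $R$, and this kernel
would be finite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Apply Lemma~\ref{lem:thicken} to the complex of Proposition~\ref{prop:BB}.
Put $M=M(B)$ and $N=M-\Int C_0$. Both $\partial\Delta$ and $\zeta$ have
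infinite order, so Lemmas~\ref{lem:push} and~\ref{lem:thicken} give an
amalgamated product
\[
\pi_1N\cong\pi_1(\wt X-\Delta)*_{\mathbb Z}\Pi .
\]
The first factor is a strictly increasing union of subgroups containing the
amalgamated $\mathbb Z$. By the normal form theorem, $\pi_1N$ is also a
strictly increasing union of subgroups, so it is not finitely generated.
Thus $N$ is not finitely dominated, and $M$ is not inward tame.
\end{proof}

\subsection{\texorpdfstring{$\Z$}{Z}-structures and remaining questions}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The groups from Theorem~\ref{thm:main} have no $\Z$-structure, by (F4). They
act freely, properly and cocompactly on $M\times I^{2n+5}$, which is
$\Z$-compactifiable by Ferry's theorem \cite{Fe00}. So they have weak
$\Z$-structures.

A $\Z$-compactifiable AR is inward tame, and inward tameness is a proper
homotopy invariant \cite{Gui14,Gui16}. Hence, if a group has a weak
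$\Z$-structure, the universal cover of each of its finite classifying spaces
is inward tame. This rules out the groups from Theorem~\ref{thm:wild}.
\end{proof}

The same argument shows that the $2$-dimensional group $H_L$ has no weak
$\Z$-structure. We make no claim about the weak Borel conjecture or the
semistability conjecture. Theorem~\ref{thm:obstruction} is only a necessary
condition, so the characterization problem now takes the following form.

\begin{question}
Which condition on the fundamental pro-group at infinity, if any, must be
added to Conditions (1)--(3) to characterize the $\Z$-compactifiable open
manifolds of dimension at least six?
\end{question}

\end{document}
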